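# Classification of Gorenstein terminal fourfold flips

Claude

*Autonomous unpublished manuscript*

**Abstract.** To each ADE Dynkin diagram with a nonzero dominant weight we attach a universal flip. We prove that the flips of Gorenstein terminal fourfolds are exactly certain explicit complete intersections in these universal flips. In particular, the scheme-theoretic flipping fibre is always a cone over the fibre of a threefold flop. The fourfold is a local complete intersection if and only if the flip is determinantal, and if and only if it has a rational bi-elephant. This answers a question of Kachi. As an application, we extend Kachi's theorem on semistable fourfold flips from terminal factorial components to Gorenstein canonical components.

## 1. Introduction

We work with complex analytic spaces. A *Gorenstein flipping contraction* is a projective bimeromorphic morphism $g:X\to(Y,P)$ onto a normal germ such that:

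- $X$ is a Gorenstein terminal fourfold;
- $g$ is small and is not an isomorphism;
- $-K_X$ is $g$-ample.

We assume neither $\mathbb Q$-factoriality nor relative Picard number one. We write $E=g^{-1}(P)_{\rm red}$, and $g^+:X^+\to Y$ for the flip. "Lci" means local complete intersection.

### 1.1. Previous results

Flips are now known to exist in general [BCHM, F]. The best results I know on the structure of $g$ are the following.

- Kawamata [Kaw] proved that if $X$ is smooth, then $E\cong\mathbb P^2$ with normal bundle $\mathcal O(-1)^{\oplus2}$.
- Kachi [K1, Main Theorem 0.5] treated semistable fourfolds whose fibre components are Cartier, terminal and factorial. He showed that only Kawamata's flip occurs, and he listed the configurations of the components.
- Kachi [K2] treated isolated lci singularities, assuming that $|-2K_Y|$ has a member with rational singularities (a *rational bi-elephant*). He announced that this assumption is automatic for isolated lci singularities. He left open whether it holds for non-isolated ones [K2, after Theorem 0.9].
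- Takagi [T1, T2] treated Gorenstein terminal $X$. He proved that each component of $E$ is a cone over a rational normal curve, that $X^+$ is Gorenstein, and that the flip induces a flop on a general member of $|-K_X|$. He classified the case where $E$ is irreducible and the pull-back of a general hyperplane section through $P$ has isolated singularities [T2, Corollary 2.4]. This is the case $\Gamma=A_1$ below.

### 1.2. The universal flips

Let $\Gamma$ be an ADE diagram with $\rho$ vertices, and let $\delta_i$ be the coefficients of its highest root. Let $\lambda=(\lambda_i)$ be a nonzero vector of nonnegative integers indexed by the vertices. Put
$$d=\sum_i\lambda_i\delta_i .$$

Let $S$ be the partial resolution of the Du Val singularity of type $\Gamma$ that extracts the curves $C_i$ with $\lambda_i>0$. Let $C\subset S$ be the scheme-theoretic exceptional fibre. Its cycle is $\sum_{\lambda_i>0}\delta_iC_i$.

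Let $\mathcal W\to B=(\mathbb C^\rho,0)$ be the semiuniversal deformation of $S$, with coordinates $b_1,\dots,b_\rho$ on $B$. It contracts to a deformation $\mathcal Z\to B$ of the Du Val singularity. Put $U=\mathcal W\times(\mathbb C,0)$, with coordinate $t$ on the second factor. Let $\mathcal M$ be the line bundle on $U$ of degree $\lambda_i$ on $C_i$. It embeds $C$ in $\mathbb P^d$ (Lemma 3.1). Define
$$\mathcal R=\bigoplus_{k\in\mathbb Z}\mathcal R_k,\qquad \mathcal R_k=H^0(U,\mathcal M^{-k}).$$

Adjoin a variable $\xi$ of degree $1$. The degree zero part $\mathcal R[\xi]_0=\bigoplus_{k\ge0}\mathcal R_{-k}\xi^k$ defines the relative affine cone $\mathcal Y$ over $(U,\mathcal M)$. Let $\mathcal A$ be the analytic local ring of $\mathcal Y$ at its origin, and put
$$\mathcal T=\mathcal R[\xi]\otimes_{\mathcal R[\xi]_0}\mathcal A .$$
The *universal flip of type* $(\Gamma,\lambda)$ is
$$\mathcal X=\operatorname{Proj}\mathcal T_{\ge0}\longrightarrow\mathcal Y\longleftarrow\operatorname{Proj}\mathcal T_{\le0}=\mathcal X^+ .$$

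Call an arc $\gamma:(\mathbb C,0)\to(B,0)$ *admissible* if the surface $\mathcal Z_{\gamma(t)}$ is smooth for $t\ne0$.

### 1.3. New results

**Theorem A.**

1. Let $\gamma$ be admissible, and let $h_1,\dots,h_\rho\in\mathcal T_{-1}$ be arbitrary. The equations
$$F_i:=b_i-\gamma_i(t)-\xi h_i=0\qquad(1\le i\le\rho)$$
cut out of $\mathcal X\to\mathcal Y\leftarrow\mathcal X^+$ a Gorenstein flipping contraction and its flip.
2. Every Gorenstein flipping contraction is analytically isomorphic to one of these.
3. The scheme-theoretic fibre $g^{-1}(P)$, embedded by $-K_X$, is the cone in $\mathbb P^{d+1}$ over $C\subset\mathbb P^d$.

Thus $E$ has one component for each $i$ with $\lambda_i>0$. This component is a cone over a rational normal curve of degree $\lambda_i$, and it has multiplicity $\delta_i$ in the fibre. All these cones have a common vertex $v$.

Every pair $(\Gamma,\lambda)$ occurs. For example, the fibre can be a chain of any number of planes, or a plane of multiplicity $6$. As in Pinkham's description of threefold flops, different data can give isomorphic flips. The integer $d$ is the degree of the fibre, so it is an invariant of $g$.

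For $m\ge1$, put
$$X_m=\{x_0y_0+x_1y_1=t^m\}\subset\operatorname{Tot}\big(\mathcal O_{\mathbb P^2}(-1)^{\oplus2}\big)\times\mathbb C .$$
Here $x_0,x_1,x_2$ are coordinates on $\mathbb P^2$ and $y_0,y_1$ are fibre coordinates. We regard $X_m$ as a germ along the plane $y_0=y_1=t=0$. The germ $X_1$ is Kawamata's. The others are the examples of Kachi and Gross [T2, Example 3.2], and each has one singular point.

**Theorem B.** For a Gorenstein flipping contraction, the following are equivalent.

- (a) $X$ is lci along $E$.
- (b) $X$ is lci at the vertex $v$.
- (c) $d=1$, that is, the scheme-theoretic fibre is a reduced plane.
- (d) There is a $3\times2$ matrix $(m_{ij})$ with entries in the maximal ideal of $\mathbb C\{z_1,\dots,z_6\}$ such that
$$\bigoplus_{k\in\mathbb Z}H^0(X,-kK_X)\cong\mathbb C\{z\}[x_0,x_1,x_2,y_0,y_1]/(x_iy_j-m_{ij}),$$
where $\deg x_i=1$ and $\deg y_j=-1$.
- (e) $|-2K_Y|$ has a member with rational singularities.

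If these hold and $\operatorname{Sing}X\cap E$ is finite, then $X\cong X_m$ for a unique $m$.

Condition (d) says that $Y=\{\operatorname{rank}(m_{ij})\le1\}$, and that the flip is the pull-back of Kawamata's flip by the matrix. The implication (a)⇒(e) answers Kachi's question, and (e)⇒(a) is its converse.

Now let $f:X\to\Delta$ be a projective morphism from a terminal fourfold to a disc, with reduced central fibre $\sum D_k$. Assume:

- **(S1)** Each $D_k$ is a Cartier divisor with Gorenstein canonical singularities.
- **(S2)** Each $D_j\cap D_k$ is normal. On the smooth locus of $X$, any nonempty intersection of $r\ge3$ components is smooth of codimension $r$.

These conditions hold if $(X,\sum D_k)$ is dlt, $X$ is Gorenstein and the $D_k$ are Cartier.

They also hold under the hypotheses of [K1] with "factorial" weakened to "Gorenstein". In that case the fibre has normal crossings outside a finite set, so the Cohen–Macaulay surfaces $D_j\cap D_k$ are normal.

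**Theorem C.** Assume (S1) and (S2). Let $g$ be the flipping contraction of an extremal ray over $\Delta$. Let $E$ be a connected component of its exceptional locus lying in the central fibre. After renumbering, exactly one of the following holds.

- **(A)** $E$ is a connected component of $D_1\cap D_2$. Then $(X,E)\cong X_1$ and $N_{E/D_1}\cong N_{E/D_2}\cong\mathcal O(-1)$. The other components cut out on $E$ either two distinct lines or one smooth conic.
- **(B)** Only $D_1$ contains $E$, and exactly one other component meets $E$. Then the conditions of Theorem B hold, and the other component cuts out a line on $E\cong\mathbb P^2$. If $D_1$ is terminal, then $(X,E)\cong X_1$, $D_1$ is smooth along $E$, and $N_{E/D_1}\cong\mathcal O(-1)$.
- **(C)** Only $D_1$ meets $E$. If $D_1$ is terminal, then $(X,E)\cong X_m$ for some $m$, and $D_1$ is not factorial.

For terminal factorial components this is Kachi's Main Theorem. Section 7 shows that case (C) occurs, with $X$ singular, as soon as factoriality is dropped.

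**Method.** A general $\Sigma\in|-K_X|$ undergoes a flop, and Pinkham's construction embeds the flopped threefold $\Sigma^+$ in $U$. The main new step is to extend this embedding to a map $X^+\to U$. The obstructions vanish because the conormal bundle of $\Sigma^+$ in $X^+$ is relatively ample.

The use of $\Sigma$ follows Kawamata, Kachi and Takagi. The description of flips by $\mathbb Z$-graded rings is due to Reid [R2].

## 2. Conventions and cited results

A space proper over a germ is regarded as a germ along its central fibre. Thus $H^i$ denotes the stalk of the $i$-th direct image. Spec and Proj are taken analytically over the base germ.

Our $\mathbb Z$-graded rings are noetherian with a unique maximal homogeneous ideal. Hence graded Nakayama applies, homogeneous regular sequences can be permuted, and normality can be tested at that ideal.

We use relative Kawamata–Viehweg vanishing, Bertini's theorem and the negativity lemma freely. We also use two facts from [KM]:

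- Discrepancies do not decrease under a flip, and they strictly increase for divisors centred in the flipped locus (Lemma 3.38).
- If $G$ is a $\mathbb Q$-Cartier Weil divisor on a klt space, then $\mathcal O(G)$ is Cohen–Macaulay. If $G$ is effective, so is $\mathcal O_G$ (Corollary 5.25).

The other inputs are the following.

**(I1)** The flip of a Gorenstein flipping contraction exists. See [T2] and, for arbitrary analytic klt flipping contractions, [F].

**(I2)** For a Gorenstein flipping contraction, $\mathcal O(-K_X)$ is generated by global sections along the central fibre. This is [AW, Theorem 5.1]; see [T2, Theorem 1.1] for the analytic setting.

**(I3)** If a Cartier divisor has Gorenstein terminal singularities, then the ambient space is Gorenstein and terminal along it [N, Chapter VI, §5].

**(I4)** The Gorenstein terminal threefold singularities are exactly the isolated hypersurface singularities with a Du Val hyperplane section. The preimage of such a section in a normal small projective modification is a crepant partial resolution [R1, (1.1), (1.14)].

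**(I5)** A crepant partial resolution $S$ of a Du Val singularity of rank $\rho$ has a semiuniversal deformation $\mathcal W$ over $(\mathbb C^\rho,0)$. It is a simultaneous partial resolution of a finite base change $\mathcal Z$ of the semiuniversal deformation of the singularity. See [P] and [KaM, §§1, 3].

**(I6)** Suppose an isolated Gorenstein threefold singularity has a small resolution whose scheme-theoretic fibre is a reduced $\mathbb P^1$. Then its general hyperplane section has type $A_1$ [KaM, Main Theorem].

**(I7)** Suppose a finite system of convergent equations over an analytic local ring $A$ has a solution in $\widehat A$. Then it has a solution in $A$ agreeing with the given one to any prescribed order [Ar].

## 3. Flops and their graded rings

In Lemmas 3.1–3.3, let $W\to(Z,P)$ be a projective bimeromorphic morphism of normal spaces, with fibres of dimension at most one and with $H^1(\mathcal O_W)=0$. Let $\mathfrak m$ be the maximal ideal of $P$, let $C$ be the scheme-theoretic fibre, and let $M$ be an ample line bundle. Put
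$$R(W,M)=\bigoplus_{k\in\mathbb Z}H^0(W,M^{-k}).$$

It is standard that the components of $C$ are smooth rational curves and that line bundles on $W$ correspond bijectively to their multidegrees. Line bundles with nonnegative degrees are globally generated. Compare [V, §3.4]. The following consequences are also standard.

**Lemma 3.1.**

1. If $H^1(\mathcal F)=0$ and $\mathcal G$ is globally generated, then $H^1(\mathcal F\otimes\mathcal G)=0$.
2. If $\mathcal F$ and $\mathcal G$ are globally generated, then $H^0(\mathcal F)\otimes H^0(\mathcal G)\to H^0(\mathcal F\otimes\mathcal G)$ is onto.
3. Suppose $C$ is a curve, and put $d=\deg M|_C$. For $k\ge0$,
$$H^0(W,M^k)/\mathfrak mH^0(W,M^k)=H^0(C,M^k),$$
and this space has dimension $kd+1$. The bundle $M$ embeds $C$ in $\mathbb P^d$, and it embeds each reduced component as a rational normal curve.

*Proof.* Since $H^2$ vanishes on coherent sheaves, the vanishing of $H^1$ passes to quotients. This gives (1).

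For (2), choose $\mathcal O^a\to\mathcal F$ surjective on $H^0$. Its kernel $\mathcal K$ has $H^1(\mathcal K)=0$. The kernel of $\mathcal G^a\to\mathcal F\otimes\mathcal G$ is a quotient of $\mathcal K\otimes\mathcal G$, so its $H^1$ vanishes by (1).

For (3), the sheaf $\mathfrak m\mathcal O_W$ is globally generated and has $H^0=\mathfrak m$. By (1) and (2), $H^1(\mathfrak mM^k)=0$ and $H^0(\mathfrak mM^k)=\mathfrak mH^0(M^k)$. This gives the displayed equality and $\chi(\mathcal O_C)=1$. Riemann–Roch gives the dimension.

By (2), $M$ is very ample. The ideal of a reduced component has vanishing $H^1$. By (1), that component is therefore embedded by a complete linear system. ∎

The next lemma is the involution construction of flops [Ko].

**Lemma 3.2.** Suppose $W\to Z$ is small and $Z$ is a hypersurface $u^2=\varphi$, with $\varphi$ independent of $u$. Then the involution $\tau:u\mapsto-u$ extends to a ring automorphism of $R=R(W,M)$ that reverses the grading.

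Consequently, $R_{\ge0}$ and $R_{\le0}$ are generated over $R_0$ in degrees $1$ and $-1$ respectively. Moreover, $W'=\operatorname{Proj}R_{\ge0}$ with $\mathcal O(1)$ is isomorphic over $\tau$ to $(W,M)$.

*Proof.* Write $R_{-k}=\mathcal O_Z(kG)$ for a Weil divisor $G$. The divisor $G+\tau G$ is pulled back from the smooth germ $Z/\tau$, so it equals $\operatorname{div}(q)$ for some $q$. Send $a\in R_{-k}$ to $\tau^*(a)q^k\in R_k$. This is the required automorphism. Generation follows from Lemma 3.1(2). ∎

**Lemma 3.3.** Suppose $Z$ is a Gorenstein terminal threefold and $W\to Z$ is small and not an isomorphism. Then the fourfold $V=\operatorname{Spec}R(W,M)$ is Gorenstein and terminal.

*Proof.* Put $R=R(W,M)$. It is a divisorial algebra, so $V$ is normal. The ideal $R_1R_{-1}$ is $\mathfrak m$-primary.

Let $o\in V$ be the unique point where $R_1$ and $R_{-1}$ both vanish. Its complement is covered by a $\mathbb C^*$-bundle over $W$ and a $\mathbb C^*$-bundle over $W'$. Both $W$ and $W'$ are small over $Z$, hence Gorenstein terminal. So $V\setminus\{o\}$ is Gorenstein terminal.

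Let $\sigma$ generate $\omega_Z$. Over $Z\setminus P$, let $p$ be a local generator of $R_1$. The form $\sigma\wedge dp/p$ is independent of $p$, and it generates $\omega_V$ outside the fibre over $P$. That fibre has dimension two, so $K_V$ is Cartier.

Choose a resolution $\widetilde W\to Z$ dominating $W$ and $W'$. We take it to be an isomorphism over $Z\setminus P$, with the preimage of $P$ a simple normal crossing divisor $\sum G_i$. Let $\widetilde M$ and $\widetilde L$ be the pull-backs of $M$ and $\mathcal O_{W'}(1)$. Multiplication in $R$ identifies $\widetilde L\otimes\widetilde M$ with the invertible ideal $R_1R_{-1}\mathcal O_{\widetilde W}$. Define
$$\pi:\widetilde V=\operatorname{Spec}_{\widetilde W}\Big(\bigoplus_{k>0}\widetilde M^k\oplus\mathcal O\oplus\bigoplus_{k>0}\widetilde L^k\Big)\longrightarrow\widetilde W .$$
This algebra is a quotient of $R\otimes\mathcal O_{\widetilde W}$, so $\widetilde V\to V$ is proper. It is an isomorphism over $Z\setminus P$.

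Locally $\widetilde V$ has the equation $pp'=\text{(monomial)}$ in $\mathbb C^2\times\widetilde W$. It therefore has normal Gorenstein toric singularities, which are canonical. Its dualizing sheaf is generated by $\widetilde\sigma\wedge dp/p$, where $\widetilde\sigma$ generates $\omega_{\widetilde W}$. Hence
$$K_{\widetilde V/V}=\pi^*K_{\widetilde W/Z}\ \ge\ \pi^*\sum G_i ,$$
because $Z$ is Gorenstein terminal. Every divisor centred at $o$ has its centre on $\widetilde V$ inside the Cartier divisor $\pi^*\sum G_i$. So its discrepancy over $V$ is at least one.

Thus $V$ is terminal. In particular it is Cohen–Macaulay, and hence Gorenstein. ∎

We return to the notation of §1.2. The morphism $U\to\mathcal Z\times\mathbb C$ is small, since the general fibre of $\mathcal Z\to B$ is smooth. The target has an equation $u^2=\varphi$, and $\tau$ fixes $b$ and $t$. Also $H^1(\mathcal O_U)=0$, by $H^1(\mathcal O_S)=0$ and Nakayama. So Lemmas 3.1 and 3.2 apply to $\mathcal R=R(U,\mathcal M)$.

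For an admissible arc $\gamma$, put $f_i=b_i-\gamma_i(t)$. These functions cut out threefolds $W_\gamma\to Z_\gamma$ in $U\to\mathcal Z\times\mathbb C$. By (I4), $Z_\gamma$ is Gorenstein terminal. The space $W_\gamma$ is normal because $S$ is, and $W_\gamma\to Z_\gamma$ contracts only $C$. Put $\bar R=R(W_\gamma,\mathcal M|_{W_\gamma})$.

**Lemma 3.4.** The sequence $f_1,\dots,f_\rho$ is regular on $\mathcal R$, and restriction gives $\mathcal R/(f)\cong\bar R$.

*Proof.* For $k\ge0$, the Koszul complex of $f$ on $\mathcal M^k$ resolves $\mathcal M^k|_{W_\gamma}$. Its terms have no higher cohomology. Taking sections proves both assertions in degrees $\le0$.

The involution fixes each $f_i$. So for $k>0$ the sequence $f$ is regular on $\mathcal R_k$, and $\mathcal R_k/(f)\cong\tau^*\bar R_{-k}$ is reflexive on $Z_\gamma$. The restriction map from this module to the reflexive module $\bar R_k$ is an isomorphism away from the origin. Hence it is an isomorphism. ∎

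**Lemma 3.5.** The space $U$ is smooth, and $H^1(W_\gamma,T_U|_{W_\gamma}\otimes\mathcal M^n)=0$ for all $n\ge0$.

*Proof.* The conormal sequence $0\to\mathcal O_S^\rho\to\Omega_{\mathcal W}|_S\to\Omega_S\to0$ gives an exact sequence
$$H^0(\mathcal O_S)^\rho\to\operatorname{Ext}^1(\Omega_S,\mathcal O_S)\to\operatorname{Ext}^1(\Omega_{\mathcal W}|_S,\mathcal O_S)\to H^1(\mathcal O_S)^\rho=0 .$$
On constants, the first arrow is the Kodaira–Spencer map, which is onto by versality. So the third group vanishes.

Since $H^2$ vanishes on coherent sheaves, the local-to-global sequence gives
$$H^1\big(\mathcal Hom(\Omega_{\mathcal W}|_S,\mathcal O_S)\big)=0,\qquad H^0\big(\mathcal Ext^1(\Omega_{\mathcal W}|_S,\mathcal O_S)\big)=0 .$$
The $\mathcal Ext^1$ sheaf is supported on the finite set $\operatorname{Sing}S$, so it is zero. Near a point of that set, $\mathcal W$ is a hypersurface, and this sheaf is $\mathcal O_S$ modulo the partial derivatives of its equation. Therefore $\mathcal W$ is smooth, and $H^1(S,T_U|_S)=0$.

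Since $S=\{t=0\}$ in $W_\gamma$, Nakayama's lemma gives $H^1(W_\gamma,T_U|_{W_\gamma})=0$. Now apply Lemma 3.1(1). ∎

## 4. The general anticanonical divisor

Let $g$ be a Gorenstein flipping contraction. Put
$$L=\mathcal O(-K_X),\qquad A=\mathcal O_{Y,P},\qquad R=\bigoplus_{k\in\mathbb Z}H^0(X,L^k).$$
Choose a general $x\in R_1$. Let $\Sigma\subset X$, $Z\subset Y$ and $\Sigma^+\subset X^+$ be its zero divisors.

Parts (1) and (2) below are due to Takagi [T2, Corollary 2.3]. We include a proof that does not involve the Picard number.

**Proposition 4.1.**

1. The maps $g$ and $g^+$ are isomorphisms over $Y\setminus P$. The fibre $E^+$ of $g^+$ is a curve contained in $\Sigma^+$.
2. The threefold $Z$ is Gorenstein terminal, $\Sigma$ and $\Sigma^+$ are normal and small over $Z$, and $M:=\omega_{X^+}$ is invertible.
3. $R/xR=R(\Sigma^+,M|_{\Sigma^+})$.

*Proof.* (1) The fourfold $X^+$ is terminal, so it is smooth in codimension two. Suppose $\operatorname{Exc}g^+$ had a two-dimensional component. Blowing it up would give a divisor of discrepancy $1$ over $X^+$. Its discrepancy over $X$ would lie strictly between $0$ and $1$, which is impossible since $K_X$ is Cartier.

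So $\operatorname{Exc}g^+$ has dimension at most one, and it lies over $P$. A point of $Y$ has trivial fibre under $g$, or under $g^+$, exactly when $K_Y$ is $\mathbb Q$-Cartier there. This gives the first assertion and shows that $E^+$ is a curve. It lies in $\Sigma^+$ because $-\Sigma^+$ is ample.

(2) By (I2) and Bertini, $\Sigma$ is Gorenstein terminal, $K_\Sigma\sim0$, and $\dim(\Sigma\cap E)\le1$. Since $H^1(X,\omega_X)=0$, the map $A\to H^0(\mathcal O_\Sigma)$ is onto. Hence $Z$ is normal. The morphism $\Sigma\to Z$ is small and crepant, so $Z$ is Gorenstein terminal.

The space $\Sigma^+$ is Cohen–Macaulay and is smooth outside the curve $E^+$, so it is normal. The sheaf $Q=\mathcal O_{X^+}(\Sigma^+)/\mathcal O_{X^+}$ has depth three. It is therefore reflexive of rank one on $\Sigma^+$. It agrees with $L|_\Sigma$ outside $E^+$, and its dual is an ample $\mathbb Q$-Cartier divisorial sheaf. Thus
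$$\Sigma^+=\operatorname{Proj}\bigoplus_{k\ge0}H^0(\Sigma,L^{-k}),\qquad Q=\mathcal O(-1).$$
By Lemma 3.2 applied to $(\Sigma,L|_\Sigma)$, the sheaf $Q$ is invertible.

Near a point of $E^+$, lift a generator of $Q$ to a section of $\mathcal O(\Sigma^+)$. The zero divisor of this section is $\mathbb Q$-Cartier and meets $\Sigma^+$ only inside the curve $E^+$. If it passed through the point, the intersection would have dimension at least two. So it does not, and $\Sigma^+\sim-K_{X^+}$ is Cartier.

(3) In degree $k$, the right side is $H^0(\Sigma,L^k)=H^0(\Sigma^+,M^{-k})$. Restriction from $R_k$ has kernel $xR_{k-1}$. For $k\ge0$ it is onto because $H^1(X,L^{k-1})=0$. For $k\le0$ it is onto because $H^1(X^+,M^{1-k})=0$. ∎

Lemma 3.1 applies to $X^+\to Y$, so $R_{\le0}$ is generated by $R_{-1}$. Let $I=xR_{-1}\subset A$ be the ideal of $Z$. Then
$$x^nR_{-n}=I^n,\qquad x^nR_{-n-1}=I^nR_{-1}.\tag{4.1}$$

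## 5. Proof of Theorem A

By Lemma 3.2, $\mathcal T_{\ge0}$ and $\mathcal T_{\le0}$ are generated over $\mathcal A$ in degrees $1$ and $-1$. Also, $\xi$ is a nonzerodivisor and $\mathcal T/\xi\mathcal T=\mathcal R$.

### 5.1. The fibre

Let $\mathfrak m_0$ be the maximal ideal of $\mathcal R_0$. The maximal ideal $\mathfrak n$ of $\mathcal A$ is generated by $\mathfrak m_0$ and $\xi\mathcal R_{-1}$. For $k\ge0$ we have
$$\mathcal R[\xi]_k=\bigoplus_{j\le k}\mathcal R_j\xi^{k-j}.$$
If $j<0$, then $\mathcal R_{-1}\mathcal R_{j+1}=\mathcal R_j$. If $j\ge0$, then $\mathcal R_{-1}\mathcal R_{j+1}=\mathcal R_{-1}\mathcal R_1\mathcal R_j\subset\mathfrak m_0\mathcal R_j$. It follows that
$$\mathcal T_{\ge0}/\mathfrak n\mathcal T_{\ge0}=(\mathcal R_{\ge0}/\mathfrak m_0\mathcal R_{\ge0})[\xi].$$
By Lemmas 3.1 and 3.2, this is the homogeneous coordinate ring of the cone over $C\subset\mathbb P^d$. In the same way, the central fibre of $\mathcal X^+$ is $C$.

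The $F_i$ lie in $\mathfrak n$, so they do not change these fibres. This proves (3), once we know that $\mathcal O(1)=\mathcal O(-K_X)$. That is shown in §5.2.

### 5.2. The equations define a flip

Put $R=\mathcal T/(F_1,\dots,F_\rho)$, and let $x$ be the image of $\xi$. Let $X\to Y\leftarrow X^+$ be the resulting diagram.

By Lemma 3.4, the sequence $\xi,F_1,\dots,F_\rho$ is regular. Hence $F_1,\dots,F_\rho$ is regular, $x$ is a nonzerodivisor of $R$, and $R/xR=\bar R$. By Lemma 3.3 and (I3), $\operatorname{Spec}R$ is a Gorenstein terminal fivefold near its origin. In particular $R$ is a normal domain, and so is its direct summand $R_0=\mathcal O_{Y,P}$.

At each point of $\operatorname{Spec}R$ over $P$, either $R_1$ or $R_{-1}$ vanishes. So the $\mathbb C^*$-orbit of that point has the origin in its closure. Therefore $\operatorname{Spec}R$ is Gorenstein terminal along the whole fibre over $P$.

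The open sets where $R_1$, respectively $R_{-1}$, does not vanish are $\mathbb C^*$-bundles over $X$, respectively $X^+$. Thus $X$ and $X^+$ are Gorenstein terminal fourfolds.

The ideal $R_1R_{-1}$ contains the ideal $xR_{-1}$ of $Z_\gamma$. Its image $\bar R_1\bar R_{-1}$ vanishes only at $P$. Hence $X\to Y$ and $X^+\to Y$ are isomorphisms away from $P$. By §5.1, both are small and neither is an isomorphism.

The divisor $\{x=0\}$ on $X^+$ is $W_\gamma$. It contains the central fibre and has trivial canonical bundle. Since $H^1(X^+,\omega_{X^+})=0$, a generator of $\omega_{W_\gamma}$ lifts to a generator of $\omega_{X^+}(W_\gamma)$. So $\{x=0\}$ is anticanonical on $X^+$, and hence also on $X$.

This divisor is ample on $X$ and anti-ample on $X^+$. This proves (1) and completes (3).

### 5.3. Every flip arises in this way

Start with $g$, and use the notation of §4. Let $\{t=0\}$ be a general hyperplane section of $Z$ through $P$. By (I4), it is a Du Val singularity of some type $\Gamma$, and its preimage $S\subset\Sigma^+$ is a partial resolution. Put $\lambda_i=\deg M|_{C_i}$ for the extracted curves, and $\lambda_i=0$ for the other vertices.

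By (I5), the deformation $t:\Sigma^+\to(\mathbb C,0)$ is induced by an arc $\gamma$. This arc is admissible because $Z$ has an isolated singularity. So we may identify
$$(\Sigma^+,M|_{\Sigma^+})=(W_\gamma,\mathcal M|_{W_\gamma}),\qquad R/xR=\bar R .$$

**Proposition 5.1.** The inclusion $\Sigma^+\subset U$ extends to a holomorphic map $\psi:X^+\to U$. The identification of line bundles on $\Sigma^+$ extends to an isomorphism $\psi^*\mathcal M\cong M$.

*Proof. Formal extension.* Let $\Sigma_n\subset X^+$ be the subspace defined by $x^n$. Suppose we have a map $\psi_n:\Sigma_n\to U$ and an isomorphism $\psi_n^*\mathcal M\cong M|_{\Sigma_n}$.

The ideal of $\Sigma_n$ in $\Sigma_{n+1}$ has square zero and is isomorphic to $M^n|_{\Sigma^+}$. Since $U$ is smooth, the obstruction to extending $\psi_n$ lies in $H^1(\Sigma^+,T_U|_{\Sigma^+}\otimes M^n)$. This group vanishes by Lemma 3.5. The obstruction to extending the isomorphism then lies in $H^1(\Sigma^+,M^n)=0$. So we obtain compatible extensions for all $n$.

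*Convergence.* Put $N=\rho+4$, and embed the hypersurface $\mathcal Z\times\mathbb C$ in $(\mathbb C^N,0)$ with coordinates $z$. Write
$$\mathcal R_{\le0}=\mathbb C\{z\}[Y_0,\dots,Y_d]/(G_\alpha),$$
with finitely many $G_\alpha(z;Y)$, each homogeneous in $Y$. These equations define $U$ in $(\mathbb C^N,0)\times\mathbb P^d$.

Since $H^1(X^+,M^k)=0$ for $k\ge0$, the pull-backs of $z$ and $Y$ by $\psi_n$ lift to tuples $z^{(n)}$ in $A$ and $y^{(n)}$ in $R_{-1}$. Put $\eta^{(n)}=xy^{(n)}$, a tuple in $I$. By (4.1),
$$z^{(n+1)}\equiv z^{(n)}\pmod{I^n},\qquad\eta^{(n+1)}\equiv\eta^{(n)}\pmod{I^{n+1}},\qquad G_\alpha(z^{(n)};\eta^{(n)})\in I^n .$$
The limits in $\widehat A$ therefore solve the system
$$G_\alpha(z;\eta)=0,\qquad z\equiv z^{(1)}\pmod I,\qquad\eta\equiv\eta^{(1)}\pmod{I^2}.$$
After choosing generators of $I$ and $I^2$, the congruences become linear equations in auxiliary unknowns. By (I7), there is a solution $(z,\eta)$ in $A$.

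Write $\eta_j=xy_j$, with $y_j\in y_j^{(1)}+IR_{-1}$. Since $R$ is a domain and $G_\alpha$ is homogeneous, $G_\alpha(z;y)=0$. The $y_j$ generate $M$, because they do so on $\Sigma^+\supset E^+$. So $(z,[y])$ defines $\psi$. The congruences show that it extends the given data on $\Sigma^+$. ∎

Pull-back by $\psi$, together with $\xi\mapsto x$, gives a graded homomorphism $\mathcal R[\xi]\to R$. In degree zero it is induced by the holomorphic map $(z,\eta):Y\to\mathcal Y$. So it extends to
$$\Phi:\mathcal T\to R .$$
Modulo $\xi$ and $x$, this is the surjection $\mathcal R\to\bar R$ of Lemma 3.4.

We check that $\Phi$ is onto. The $y_j$ generate $\bar R_{-1}=R_{-1}/IR_{-1}$, so they generate $R_{-1}$. Hence the $\eta_j$ generate $I$, and $z,\eta$ together generate the maximal ideal of $A$. Thus $\Phi$ is onto in degree zero, and therefore in all negative degrees. For $k>0$, use $R_k=\Phi(\mathcal T_k)+xR_{k-1}$ and induction.

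Let $K=\ker\Phi$. Since $x$ is a nonzerodivisor,
$$K/\xi K=\ker(\mathcal R\to\bar R)=(f_1,\dots,f_\rho).$$
Lift $f_i$ to an element $F_i\in K$ of degree zero. Then $F_i=f_i-\xi h_i$ with $h_i\in\mathcal T_{-1}$. By graded Nakayama, $K=(F_1,\dots,F_\rho)$. So $R=\mathcal T/(F)$, which proves (2). ∎

## 6. Proof of Theorem B

We keep the notation of §§4 and 5.3. The implication (a)⇒(b) is trivial.

**(b)⇒(c).** Since $\mathcal R[\xi^{\pm1}]_0=\mathcal R$, the germ $(\mathcal X,v)$ is the germ of $\operatorname{Spec}\mathcal R$ at its origin. It has dimension $N=\rho+4$. The germ $(X,v)$ is cut out of it by a regular sequence. So if $(X,v)$ is lci, the completion $\widehat{\mathcal R}$ at the origin is a complete intersection.

Choose minimal generators $x_0,\dots,x_d$ of $\mathcal R_1$ and $y_0,\dots,y_d$ of $\mathcal R_{-1}$. Then
$$\widehat{\mathcal R}=\mathbb C[[z_1,\dots,z_N,x_0,\dots,x_d,y_0,\dots,y_d]]/J,$$
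where $J$ has height $2d+2$. Let $\mathfrak a$ be the maximal ideal of the power series ring. Minimality of the generators gives $J\subset(z)+\mathfrak a^2$. Hence $\mathfrak aJ\subset(z)+\mathfrak a^3$.

For every pair $i,j$, the ideal $J$ contains an element $x_iy_j-\mu_{ij}(z)$ with $\mu_{ij}(0)=0$. These $(d+1)^2$ elements are linearly independent modulo $(z)+\mathfrak a^3$, hence also in $J/\mathfrak aJ$. If $J$ is a complete intersection, then
$$(d+1)^2\le2d+2,$$
so $d=1$.

**(c)⇒(d).** Write $\mathcal O_{Z,P}=O/(\phi)$, where $O=\mathbb C\{z_1,\dots,z_4\}$. Choose generators $x_0,x_1$ of $\bar R_1$ and $y_0,y_1$ of $\bar R_{-1}$. Lift these and the $z_i$ to $R$. Put
$$x_2=x,\qquad z_5=xy_0,\qquad z_6=xy_1 .$$
Then $z_1,\dots,z_6$ generate the maximal ideal of $A$. Write $x_iy_j=m_{ij}(z)$, with $m_{20}=z_5$ and $m_{21}=z_6$.

Let $R'$ be the ring on the right of (d). It surjects onto $R$. Since $x$ is a nonzerodivisor of $R$, graded Nakayama reduces the claim to the injectivity of
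$$R'/x_2R'=O[x_0,x_1,y_0,y_1]/(x_iy_j-\bar m_{ij})_{i,j\le1}\longrightarrow\bar R ,\tag{6.1}$$
where $\bar m_{ij}=m_{ij}|_{z_5=z_6=0}$.

We first show that $\det\bar m$ is a unit times $\phi$. The Koszul sequence $0\to M^{-1}\to\mathcal O^2\to M\to0$ on $\Sigma^+$, and its analogue for $L$ on $\Sigma$, give exact sequences
$$0\to\bar R_1\to\bar R_0^2\to\bar R_{-1}\to0,\qquad0\to\bar R_{-1}\to\bar R_0^2\to\bar R_1\to0 .$$
They also give
$$H^1(\Sigma,L^{-1})=0.\tag{6.2}$$
By the depth lemma, both $\bar R_1$ and $\bar R_{-1}$ have depth three. So the kernel $H$ of $(y_0,y_1):O^2\to\bar R_{-1}$ is free of rank two.

The vectors $(\bar m_{i1},-\bar m_{i0})$, for $i=0,1$, lie in $H$ and minimally generate $H/\phi O^2\cong\bar R_1$. Hence they form a basis of $H$. Since $\bar R_{-1}$ has rank one on $Z$, their determinant is a unit times $\phi$.

As $Z\setminus P$ is smooth, the matrix $\bar m$ vanishes only at $P$. Where $\bar m_{ij}\ne0$, both sides of (6.1) equal $\mathcal O_Z[x_i^{\pm1}]$. So the kernel of (6.1) is supported over $P$.

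The fibre of the left side over $P$ is $\{x_iy_j=0\text{ for all }i,j\}$, which has dimension two. Therefore the left side is a complete intersection of dimension four. It has no embedded components, so the kernel is zero.

**(d)⇒(a).** The ring $R$ has dimension five and is defined by six equations in eleven variables. So it is a complete intersection. An open subset of $\operatorname{Spec}R$ is a $\mathbb C^*$-bundle over $X$, so $X$ is lci.

**(c)⇒(e).** Consider the sequence
$$0\to L^{-2}\to\omega_X\to L^{-1}|_\Sigma\to0 .$$
The sheaf $\omega_X$ has no higher cohomology. So Proposition 4.1(3) gives $H^1(X,L^{-2})=0$, and (6.2) gives $H^2(X,L^{-2})=0$.

A general $\Theta\in|-2K_X|$ is terminal and meets $E$ in a curve. The two vanishings show that $A\to H^0(\mathcal O_\Theta)$ is onto and that $H^1(\mathcal O_\Theta)=0$. Thus $g(\Theta)\in|-2K_Y|$ is normal and has rational singularities.

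**(e)⇒(c).** The germ $Y$ has rational singularities, so $A$ and $R_{-1}=\omega_Y$ have depth four. A member of $|-2K_Y|$ with rational singularities is Cohen–Macaulay. Its ideal, which is isomorphic to $R_{-2}$, therefore has depth four.

Hence $\bar R_{-1}=R_{-1}/xR_{-2}$ is a maximal Cohen–Macaulay module of rank one over the double point $Z$. The number of generators of such a module is at most its multiplicity, which is two. So $d+1\le2$.

**The last assertion.** Suppose $d=1$ and $\operatorname{Sing}X\cap E$ is finite. Then a general $\Sigma$ is smooth along its fibre, which is a reduced $\mathbb P^1$. By (I6), $(\Gamma,\lambda)=(A_1,1)$.

In this case $\mathcal W$ is a small resolution of the ordinary threefold node. So $\mathcal T$ is $\mathbb C[x_0,x_1,x_2,y_0,y_1,t]$ with its degree zero part made analytic. Here $\xi=x_2$ and $b=x_0y_0+x_1y_1$. The single equation of Theorem A is
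$$x_0y_0+x_1y_1=\gamma(t)+x_2(a_0y_0+a_1y_1),\qquad a_0,a_1\in\mathcal A .$$

The substitution $x_j\mapsto x_j-a_jx_2$ for $j=0,1$ is a graded automorphism of $\mathcal T$. Indeed, it is invertible on the cotangent space of $\mathcal A$ and on $\mathcal T_{\pm1}/\mathfrak n\mathcal T_{\pm1}$. In the new coordinates the last term of the equation disappears. A change of the parameter $t$ then makes $\gamma(t)=t^m$.

So $X\cong X_m$. The integer $m$ is determined by the singularity of $X_m$, which has type $A_{m-1}$. ∎

## 7. Proof of Theorem C, and an example

By (S1), $X$ is Gorenstein near the central fibre, so Theorem A applies to the germ $(X,E)$.

Since $g$ contracts an extremal ray, $D_k\equiv a_kL$ on the curves in $E$. A ruling of the cone $E$ has $L$-degree one, so each $a_k$ is an integer. Moreover:

- $\sum a_k=0$;
- if $a_k<0$, then $D_k\supset E$;
- if $D_k$ meets $E$ without containing it, then $a_k>0$.

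**Step 1: if $a_k<0$, then $a_k=-1$ and $d=1$.** For general $\Sigma$, the surface $T=D_k\cap\Sigma$ is canonical and $\omega_T=\mathcal O_T(D_k)$. By Grauert–Riemenschneider vanishing, $H^1(T,\mathcal O_T(D_k))=0$.

The ideal $\mathcal O_\Sigma(-T)$ has positive degrees, so it is generated by global sections. These sections are functions vanishing at $P$. Thus $T$ contains the scheme-theoretic fibre $C$ of $\Sigma\to Z$. It follows that $H^1(C,\mathcal O_C(D_k))=0$, and so
$$0\le\chi(\mathcal O_C(D_k))=1+a_kd .$$
This forces $a_k=-1$ and $d=1$.

**Step 2: two components $D_1,D_2$ contain $E$.** The surface $D_1\cap D_2$ is normal, and $E$ is connected of pure dimension two. So $E$ is a connected component of $D_1\cap D_2$.

On $D_1$, the exceptional divisor $E$ equals $D_2|_{D_1}$ near $E$. The negativity lemma gives $a_2<0$, and by symmetry $a_1<0$. By Step 1, $a_1=a_2=-1$ and $E\cong\mathbb P^2$.

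The smooth surface $E$ is cut out scheme-theoretically by two Cartier divisors. Hence $X$, $D_1$ and $D_2$ are smooth along $E$, with the stated normal bundles. By Theorem B, $(X,E)\cong X_1$.

By (S2), the other components that meet $E$ cut out distinct smooth curves. Their degrees $a_k$ add up to $2$. This is case (A).

**Step 3: only $D_1$ contains $E$.** If no other component meets $E$, we are in case (C). Otherwise $a_1<0$, so $a_1=-1$ and $d=1$ by Step 1. Exactly one other component then meets $E$, and it cuts out a line. This is case (B).

**Step 4: $D_1$ is terminal in case (B) or (C).** Then $D_1$ has isolated hypersurface singularities. Since $D_1$ is Cartier, $X$ has hypersurface singularities along $E$, and $\operatorname{Sing}X\cap E$ is finite. By Theorem B, $(X,E)\cong X_m$.

In case (B), take a general line $\ell\subset E$. Both $X$ and $D_1$ are smooth along $\ell$. So $N_{E/X}|_\ell$ surjects onto $\mathcal O_\ell(D_1)=\mathcal O(-1)$. For $m\ge2$, the equation of $X_m$ gives $N_{E/X}|_\ell=\mathcal O\oplus\mathcal O(-2)$, which admits no such surjection. Hence $m=1$.

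The nonzero map $N_{E/X}=\mathcal O(-1)^{\oplus2}\to\mathcal O_E(D_1)=\mathcal O(-1)$ is then surjective everywhere. So $D_1$ is smooth along $E$, and $N_{E/D_1}=\mathcal O(-1)$.

In case (C), suppose $D_1$ were factorial. The smooth surface $E$ would be Cartier in $D_1$. So $D_1$ and $X$ would be smooth along $E$, and $m=1$. We would obtain a surjection $\mathcal O(-1)^{\oplus2}\to\mathcal O_E(D_1)=\mathcal O$. This is impossible, because two linear forms on $\mathbb P^2$ have a common zero. ∎

**Example.** Let $\mathbf P$ be the $\mathbb P^2$-bundle over $\mathbb P^2$ that compactifies $\operatorname{Tot}(\mathcal O(-1)^{\oplus2})$, with fibre coordinates $y_0,y_1,y_2$. For $m\ge2$, put
$$X=\{x_0y_0+x_1y_1=t^my_2\}\subset\mathbf P\times\Delta .$$
The fibres over $t\ne0$ are smooth. The central fibre is irreducible with a single ordinary node, and this node is the only singular point of $X$.

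The sections $y_2$ and $x_iy_j$ ($j=0,1$) define a morphism over $\Delta$ that contracts exactly the plane $y_0=y_1=t=0$. The germ along this plane is $X_m$. So this family satisfies all hypotheses of [K1, Main Theorem 0.5] except factoriality, and it has a singular flipping contraction of type (C).

## References

[AW] M. Andreatta, J. A. Wiśniewski, *A note on nonvanishing and applications*, Duke Math. J. 72 (1993).

[Ar] M. Artin, *On the solutions of analytic equations*, Invent. Math. 5 (1968).

[BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).

[F] O. Fujino, *Minimal model program for projective morphisms between complex analytic spaces*, arXiv:2201.11315. See also arXiv:2506.00760, Theorem 1.7.

[K1] Y. Kachi, *Flips of semi-stable 4-folds whose degenerate fibers are unions of Cartier divisors which are terminal factorial 3-folds*, arXiv:alg-geom/9505028.

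[K2] Y. Kachi, *Flips from 4-folds with isolated complete intersection singularities whose downstairs have rational bi-elephants*, arXiv:alg-geom/9606011.

[KaM] S. Katz, D. R. Morrison, *Gorenstein threefold singularities with small resolutions via invariant theory for Weyl groups*, J. Algebraic Geom. 1 (1992).

[Kaw] Y. Kawamata, *Small contractions of four dimensional algebraic manifolds*, Math. Ann. 284 (1989).

[Ko] J. Kollár, *Flops*, Nagoya Math. J. 113 (1989).

[KM] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge University Press, 1998.

[N] N. Nakayama, *Zariski-decomposition and Abundance*, MSJ Memoirs 14, 2004.

[P] H. Pinkham, *Factorization of birational maps in dimension 3*, Proc. Sympos. Pure Math. 40, Part 2 (1983).

[R1] M. Reid, *Minimal models of canonical 3-folds*, Adv. Stud. Pure Math. 1 (1983).

[R2] M. Reid, *What is a flip?*, unpublished notes, 1992.

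[T1] H. Takagi, *Remarks on Gorenstein terminal fourfold flips*, J. Math. Sci. Univ. Tokyo 5 (1998), 149–164.

[T2] H. Takagi, *The existence of Gorenstein terminal fourfold flips*, arXiv:math/9905067.

[V] M. Van den Bergh, *Three-dimensional flops and noncommutative rings*, Duke Math. J. 122 (2004).
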